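\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Def}{Definition}[section]
\newtheorem{theorem}[Def]{Theorem}
\newtheorem{lemma}[Def]{Lemma}
\newtheorem{prop}[Def]{Proposition}
\newtheorem{cor}[Def]{Corollary}
\newcommand{\M}{\mathcal{M}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\scl}{\operatorname{scl}}
\newcommand{\wid}{\operatorname{wd}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\slp}{\operatorname{sl}}

\title{On the spectral gap of stable commutator length in mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the asymptotics of the spectral gap of stable commutator length in the mapping class group of a closed surface of genus $g$: the infimum of the positive values is $\exp(-(1+o(1))\sqrt{2g\log g})$.
In contrast, the positive values on pseudo-Anosov classes are bounded below by a constant multiple of $g^{-3}$.
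\end{abstract}

\section{Introduction}
For an element $x$ of the commutator subgroup of a group $G$, write ${\rm cl}(x)$ for the smallest $n$ such that $x$ is a product of $n$ commutators.
Its \textit{stable commutator length} is $\scl(x)=\lim_{n\to\infty}{\rm cl}(x^{n})/n$ (see \cite{Cal}).
The infimum of the positive values of $\scl$ is called the \textit{spectral gap} of $G$.

Throughout, $\Sigma_g$ is a closed oriented surface of genus $g\geq3$, $\M_g$ is its mapping class group, and $t_c$ is the right handed Dehn twist about a curve $c$.
Since $\M_g$ is perfect, $\scl$ is defined on the whole group.
Put
\[
\varepsilon_g=\inf\{\scl(f) : f\in\M_g,\ \scl(f)>0\}.
\]

Endo and Kotschick \cite{EK} and Korkmaz \cite{Kor} showed that $\scl(t_c)\geq1/(18g-6)$.
Calegari and Fujiwara \cite{CF} obtained a gap for pseudo-Anosov classes, and Bestvina, Bromberg and Fujiwara \cite{BBF} proved that $\varepsilon_g>0$.
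These results leave open how $\varepsilon_g$ depends on $g$.
The upper bounds we know of come from a nonseparating curve $c$.
Monden \cite{Mon} proved $\scl(t_c)\leq1/10$, Kotschick \cite{Kot} proved $\scl(t_c)=O(1/g)$, and Calegari, Monden and Sato \cite{CMS} proved $\scl(t_c)\leq1/(4g+6+2/g)$.

Monden's idea is to extract from the chain relation an element whose power is a product of commuting twists.
Every homogeneous quasimorphism can be evaluated exactly on such an element, and Bavard duality turns the computation into a statement about $\scl$.
Applied to several chains at once, this idea shows that $\varepsilon_g$ decays faster than any power of $g$.

\begin{theorem}\label{upper}
Let $p_1,\dots,p_k$ be distinct odd primes with $\sum(p_i-1)\leq2g-2$, and let $c$ be a nonseparating curve.
Then some $f\in\M_g$ satisfies
\[
\scl(f)=\frac{\scl(t_c)}{p_1\cdots p_k}.
\]
\end{theorem}

Our main result is that nothing substantially smaller occurs.

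\begin{theorem}\label{lower}
Let $f\in\M_g$ and suppose that $\scl(f)>0$.
\begin{description}
\item[{\rm (1)}] If $f$ is pseudo-Anosov, then $\scl(f)\geq 1/(Cg^{3})$, where $C$ is an absolute constant.
\item[{\rm (2)}] In general, $\scl(f)\geq\exp\bigl(-(1+o(1))\sqrt{2g\log g}\bigr)$, where $o(1)$ depends only on $g$.
\end{description}
\end{theorem}

By the prime number theorem, the odd primes up to $x$ have sum $(1+o(1))x^2/(2\log x)$ and product $e^{(1+o(1))x}$.
So Theorem~\ref{upper} applies to all odd primes up to $(1-o(1))\sqrt{2g\log g}$, and the two theorems together give the following.

\begin{cor}
$\displaystyle\lim_{g\to\infty}\frac{\log(1/\varepsilon_g)}{\sqrt{2g\log g}}=1$.
\end{cor}

The outline of the proof of Theorem~\ref{lower} is that of \cite{BBF}: sort the pseudo-Anosov pieces of $f$ into classes and detect a largest chiral class.
Two ingredients of that argument are too costly for our purpose.
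One is the passage to a subgroup of very large index.
The other is acylindricity, for which the effective constants of \cite{Webb} are exponential in $g$.
Propositions~\ref{sum} and \ref{count} replace them with polynomial estimates.
We do not claim that the exponent $3$ in (1) is optimal.

\section{Preliminaries}
All constants implicit in $O(\cdot)$ are absolute. The letter $C$ denotes an absolute constant which may change from line to line.

\subsection{Stable commutator lengths and quasimorphisms}
\begin{Def}
A homogeneous quasimorphism on $G$ is a function $\varphi:G\to\mathbb{R}$ such that $\varphi(x^n)=n\varphi(x)$ for all $n\in\mathbb{Z}$ and the defect $D(\varphi)=\sup_{x,y}|\varphi(xy)-\varphi(x)-\varphi(y)|$ is finite.
\end{Def}
Such a function is constant on conjugacy classes and additive on commuting elements.
If $\varphi_0$ is any function of finite defect, then $\lim\varphi_0(x^n)/n$ is a homogeneous quasimorphism of defect at most $2D(\varphi_0)$ \cite{Cal}.

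\begin{theorem}[Bavard \cite{Bav}]\label{bavard}
For $x\in[G,G]$, $\scl(x)$ is the supremum of $|\varphi(x)|/2D(\varphi)$ over homogeneous quasimorphisms of nonzero defect.
\end{theorem}

\subsection{Relations in mapping class groups}
Let $a_1,\dots,a_p$ be a chain of curves, with $p\geq3$ odd.
Its regular neighborhood has genus $(p-1)/2$ and two boundary curves $d,d'$.
We use the chain relation in the form \cite[Section 4.4]{FM}
\begin{equation}\label{chain}
(t_{a_1}^2t_{a_2}\cdots t_{a_p})^{p}=t_dt_{d'}.
\end{equation}

\subsection{Curve graphs}
A \textit{domain} is the isotopy class of an essential annulus, or of a connected essential subsurface $Y\subseteq\Sigma_g$ of complexity $\xi(Y)=3\,{\rm genus}(Y)-3+|\partial Y|\geq1$.
We give annuli complexity $0$.
Let $\C(Y)$ be the curve graph of $Y$ and $\pi_Y$ the subsurface projection, as in \cite{MM}.
Put $d_Y(A,B)={\rm diam}(\pi_YA\cup\pi_YB)$, where a domain used as an argument stands for its boundary.
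\textit{Markings} are complete clean markings.

Two distinct domains in one $\M_g$-orbit are either disjoint or \textit{overlap}, meaning that each is cut by the boundary of the other.
At most $3g$ domains in an orbit are pairwise disjoint.
A strictly increasing chain of essential, possibly disconnected, subsurfaces has length $O(g)$.

We regard a nonannular $Y$ also as a punctured surface, and write $G_Y$ for the image of the stabilizer of $Y$ in the mapping class group of that surface.
A pseudo-Anosov element $u\in G_Y$ is \textit{chiral} if no nonzero power of $u$ is conjugate in $G_Y$ to its inverse.
Its stable translation length in $\C(Y)$ is denoted by $|u|$.

The following facts hold for all surfaces with one absolute constant $\theta$.
\begin{description}
\item[(C1)] $\C(Y)$ is $\theta$-hyperbolic \cite{HPW}.
\item[(C2)] A pseudo-Anosov class $u$ of dilatation $\lambda$ on a surface of Euler characteristic $\chi$ has $|u|\geq1/(\theta\chi^2)$ \cite{GT} and $\log\lambda\geq1/(\theta|\chi|)$ \cite{Pen}.
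\item[(C3)] For $Y$ nonannular and curves $\alpha,\beta$ in minimal position, every vertex of a geodesic from $\alpha$ to $\beta$ in $\C(Y)$ is within $\theta$ of a curve composed of at most $\theta$ subarcs of $\alpha$ and $\beta$ \cite{PS,Vok}.
\item[(C4)] Projections of markings have diameter at most $\theta$. Any two markings are joined by a sequence of markings with $d_Z(x_i,x_{i+1})\leq\theta$ for all $Z$ \cite{MM}.
\item[(C5)] If $Z,Z'$ overlap and $x$ is a marking, then $d_Z(x,Z')\leq\theta$ or $d_{Z'}(x,Z)\leq\theta$. This is Behrstock's inequality \cite{Beh}, with Leininger's uniform constant \cite{Man}.
\end{description}
When $\C(Y)$ is the Farey graph, (C1)--(C3) are elementary.

\begin{Def}
A gauge on a domain $Y$ is a real function $\omega$ on pairs of vertices of $\C(Y)$, invariant under the stabilizer of $Y$, such that
\[
|\omega(a,b)|\leq d(a,b),\qquad |\omega(a,b)+\omega(b,c)-\omega(a,c)|\leq1.
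\]
For $f$ stabilizing $Y$, put $\bar\omega(f)=\lim\omega(a,f^na)/n$.
\end{Def}
The function $\bar\omega$ is independent of $a$ and is a homogeneous quasimorphism of defect at most $2$ on the stabilizer.
On an annulus with core $c$, the algebraic intersection number of arcs, with a suitable sign, is a gauge with $\bar\omega(t_c)=1$ \cite[Section 2.4]{MM}.

\section{Proofs of the main results}
\subsection{The upper bound}
\begin{proof}[Proof of Theorem~\ref{upper}]
Let $Y_i$ have genus $(p_i-1)/2$ and two boundary components.
Glue $Y_1,\dots,Y_k$ and one more two-holed surface, of genus $g-1-\sum(p_i-1)/2$, in a cycle.
The result is $\Sigma_g$, and all the gluing curves are nonseparating.
We may take $c$ to be one of them.

By (\ref{chain}) there is $R_i$, supported in $Y_i$, whose $p_i$-th power is the product of the two boundary twists.
Every homogeneous quasimorphism $\varphi$ therefore satisfies $\varphi(R_i)=2\varphi(t_c)/p_i$.
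The Chinese remainder theorem gives integers $m_i$ with
\[
m_0+\sum_{i=1}^k\frac{2m_i}{p_i}=\frac1{p_1\cdots p_k}.
\]
The factors of $f=t_c^{m_0}R_1^{m_1}\cdots R_k^{m_k}$ commute, so $\varphi(f)=\varphi(t_c)/(p_1\cdots p_k)$ for every $\varphi$.
Now apply Theorem~\ref{bavard}.
\end{proof}

\subsection{The lower bounds}
We need two propositions, which are proved in Sections~\ref{secsum} and \ref{seccount}.

\begin{prop}\label{sum}
Let $\omega$ be a gauge on $Y$, and let $\Y$ be the $\M_g$-orbit of $Y$.
There is a homogeneous quasimorphism $\Phi$ on $\M_g$ with $D(\Phi)=O(g^2)$ such that
\begin{description}
\item[{\rm (a)}] $\Phi(f)=\bar\omega(f)$ if $f$ is supported in $Y$;
\item[{\rm (b)}] $\Phi(f)=0$ if $f$ is supported in a domain $W\notin\Y$ with $\xi(W)\leq\xi(Y)$.
\end{description}
\end{prop}

\begin{prop}\label{count}
Let $u\in G_Y$ be a chiral pseudo-Anosov element.
There is a gauge $\omega$ on $Y$ such that $\bar\omega(u)\geq1/(Cg^3)$, and such that $\bar\omega(v)=0$ for every pseudo-Anosov $v\in G_Y$ with $|v|\leq|u|$ which has no nonzero power conjugate in $G_Y$ to a power of $u$.
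\end{prop}

\begin{proof}[Proof of Theorem~\ref{lower}]
A pseudo-Anosov class with positive $\scl$ is chiral.
So (1) follows from Proposition~\ref{count} with $Y=\Sigma_g$ and Theorem~\ref{bavard}.

For (2), we first evaluate an arbitrary homogeneous quasimorphism $\varphi$ on $f$.
Let $v\in G_Y$ be pseudo-Anosov.
A suitable power $v^m$ fixes all prongs at the punctures, and so has a canonical lift $\widehat{v^m}\in\M_g$, supported in $Y$, whose fractional twist coefficients along $\partial Y$ vanish.
This lift is compatible with powers and with conjugation in $\M_g$.
Put $\varphi[v]=\varphi(\widehat{v^m})/m$. It is zero unless $v$ is chiral.

Let $E(v)\subset G_Y$ be the stabilizer of the unordered pair of projective foliations of $v$.
Let $K(v)$ be the finite kernel of its action on the Teichm\"uller axis.
The quotient $E(v)/K(v)$ is infinite cyclic if $v$ is chiral, and infinite dihedral otherwise.

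Put $f$ in Nielsen--Thurston normal form.
Choose one piece from each $f$-orbit of pieces, and let $F_1,F_2,\dots$ be the first return maps.
Call two chiral return maps equivalent if an element of $\M_g$ carries one piece to the other and conjugates a nonzero power of one map to a power of the other.
In the $j$-th equivalence class choose a representative $F$, on a domain $Y_j$, and an element $u_j$ generating $E(F)/K(F)$.
Every map in the class is conjugate to an element $u_j^nk$ with $n\in\mathbb{Z}$ and $k\in K(u_j)$.
Let $n_j$ be the sum of these exponents $n$.

Say that a curve has type $0$ if it is nonseparating, and type $e$ if it cuts off genus $e\leq g/2$.
Let $t_e$ be a twist about a curve of type $e$.
Some power $f^N$ is a commuting product of canonical lifts and of powers $t_c^{k_c}$ of twists about the reducing curves.
Let $r_e$ be the sum of $k_c/N$ over the reducing curves of type $e$.
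Then
\begin{equation}\label{value}
\varphi(f)=\sum_jn_j\,\varphi[u_j]+\sum_er_e\,\varphi(t_e).
\end{equation}

\textit{Case 1: some $n_j\neq0$.}
Among such $j$, choose one for which $(\xi(Y_j),|u_j|)$ is lexicographically largest.
Apply Proposition~\ref{count} to $u_j$ and Proposition~\ref{sum} to the resulting gauge.
For $\varphi=\Phi$, every term of (\ref{value}) vanishes except $n_j\Phi[u_j]$.
Thus $|\Phi(f)|\geq1/(Cg^3)$ and $\scl(f)\geq1/(Cg^5)$.

\textit{Case 2: all $n_j=0$.}
Since $\scl(f)>0$, some $r_e$ is nonzero.
Proposition~\ref{sum}, applied to an annulus of type $e$, gives $\Phi(f)=r_e$. Hence
\begin{equation}\label{re}
\scl(f)\geq|r_e|/(Cg^2).
\end{equation}
It remains to bound the denominator of $r_e$.

If $F_i$ is pseudo-Anosov, parametrize each oriented boundary circle of its piece by $\mathbb{R}/\mathbb{Z}$ so that the prongs of the two foliations are equally spaced.
An element of $E(F_i)$ permutes the prongs, and so induces maps $x\mapsto x+\vartheta$ between these circles.
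Summing $\vartheta$ over the circles of type $e$ defines a homomorphism $\rho:E(F_i)\to\mathbb{R}/\mathbb{Z}$.
It does not depend on the origins of the circles, so it is compatible with conjugation in $\M_g$.
If $F_i$ is periodic, put $E(F_i)=K(F_i)=\langle F_i\rangle$ and define $\rho$ in the same way, using an invariant parametrization.

We may assume that $f$ acts by such rotations on all boundary circles and by linear shears on the reducing annuli.
The sum of the shears over the annuli of type $e$ is $r_e$.
Modulo $1$, this sum is determined by the rotations on the two sides of the annuli:
\[
r_e\equiv\pm\sum_i\rho(F_i)\pmod 1 .
\]
The $j$-th chiral class contributes $n_j\rho(u_j)=0$ plus an element of $\rho(K(u_j))$.
If $F_i$ is pseudo-Anosov but not chiral, choose $\iota\in E(F_i)$ exchanging the foliations.
Then $\iota^2$ and $(F_i\iota)^2$ lie in $K(F_i)$, so $2\rho(F_i)\in\rho(K(F_i))$.
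Therefore $2r_e\in\sum_i\rho(K(F_i))$ modulo $1$.

Each $\rho(K(F_i))$ is cyclic, so its order divides the order $m_i$ of a single periodic class on the $i$-th piece.
Thus $|r_e|\geq1/(2L)$, where $L={\rm lcm}(m_i)$.
Keep one piece for each value taken by the $m_i$.
The Euler characteristics $\chi_i$ of the pieces satisfy $m_i\leq42|\chi_i|$ and $\sum|\chi_i|\leq2g-2$, so only $O(\sqrt g)$ pieces are kept.
A finite cyclic group of mapping classes acts faithfully on the first homology of its piece, which has rank $|\chi_i|+1$.
Hence $L$ is the order of an element of ${\rm GL}(n,\mathbb{Z})$ with $n=2g+O(\sqrt g)$.

Levitt and Nicolas \cite{LN} proved that the largest finite order in ${\rm GL}(n,\mathbb{Z})$ is $\exp((1+o(1))\sqrt{n\log n})$.
Together with (\ref{re}), this proves (2).
\end{proof}

\subsection{Summing a gauge over an orbit}\label{secsum}
We would like to add up the gauge over all domains in which two markings are far apart, but the bounded errors would accumulate.
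To prevent this, we evaluate the gauge in each domain on neighboring domains and then maximize.
Related devices are the forcing sequences of \cite{BBFS} and the bound on staircases in \cite{BFL}.

\begin{proof}[Proof of Proposition~\ref{sum}]
Transport $\omega$ to every $Z\in\Y$, and let $\omega_Z(A,B)$ be its supremum on $\pi_ZA\times\pi_ZB$.
For markings $x,y,z$, let $T(x,y,z)$ be the set of $Z\in\Y$ in which all three mutual distances exceed $2\theta$.
If $Z,Z'$ overlap, then two of the three markings satisfy the same alternative in (C5), so $Z,Z'$ are not both in $T(x,y,z)$.
Thus the members of $T(x,y,z)$ are pairwise disjoint, and there are at most $3g$ of them.

Call $Z\in\Y$ \textit{relevant} for $(x,y)$ if $d_Z(x,y)\geq10\theta$.
Join $x$ to $y$ by a sequence $x_i$ as in (C4).
Every relevant domain lies in some $T(x,x_i,y)$, so there are finitely many.
For overlapping relevant domains, say that $Z$ \textit{precedes} $Z'$ if $d_{Z'}(x,Z)\leq\theta$.
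By (C5) this is equivalent to $d_Z(Z',y)\leq\theta$, and exactly one of the two domains precedes the other.

A possibly empty sequence $Z_1,\dots,Z_n$ of distinct relevant domains is \textit{admissible} if $Z_i$ precedes $Z_j$ whenever they overlap and $i<j$.
Let $Z_i^+$ be the first later term overlapping $Z_i$, or $y$ if there is none.
Let $Z_i^-$ be the last earlier term overlapping $Z_i$, or $x$ if there is none.
The \textit{score} of the sequence is
\[
\sum_i\bigl(\omega_{Z_i}(Z_i^-,Z_i^+)-K\bigr),
\]
where $K$ is a large absolute multiple of $g$.
Let $S(x,y)$ be the largest score, and put $w_Z(x,y)=\omega_Z(x,y)-K$.

The summand of $Z_i$ is always $w_{Z_i}(x,y)+O(1)$, so changing a neighbor $Z_i^\pm$ changes it by $O(1)$.
Terms with the same $Z_i^+$ are pairwise disjoint, and so are terms with the same $Z_i^-$.
Consequently, deleting a term $Z$ changes the score by $-w_Z(x,y)+O(g)$, with an error independent of $K$.
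We choose $K$ so large that this change is positive whenever $d_Z(x,y)<12\theta$.
Then all terms of an optimal sequence satisfy $d_Z(x,y)\geq12\theta$.

Fix markings $x,y,z$. Put $T=T(x,y,z)$ and
\[
L_x=\{Z\in\Y : d_Z(y,z)\leq2\theta,\ d_Z(x,y)\geq10\theta,\ d_Z(x,z)\geq10\theta\},
\]
and define $L_y,L_z$ symmetrically.
A sequence in $L_x$ is admissible for $(x,y)$ if and only if it is admissible for $(x,z)$, and its two scores differ by $O(g)$.
Let $\alpha_x$ be the largest such score, which is defined up to $O(g)$.
Define $\beta_x$ likewise, using $(y,x)$ and $(z,x)$.
We claim that
\begin{equation}\label{split}
S(x,y)=\alpha_x+\beta_y+\sum_{Z\in T}\max\{w_Z(x,y),0\}+O(g^2).
\end{equation}

Suppose that $Z,Z'$ are overlapping and relevant for $(x,y)$, with $d_Z(x,z)>2\theta$ and $d_{Z'}(y,z)>2\theta$.
Then $Z$ precedes $Z'$, since otherwise $z$ would violate (C5).
So among overlapping relevant domains, those in $L_x$ precede those in $T\cup L_y$, and those in $T$ precede those in $L_y$.
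Concatenate an optimal sequence in $L_x$, the members of $T$ with $w_Z(x,y)>0$, and an optimal sequence in $L_y$.
The result is admissible, and only $O(g)$ neighbors have changed.
This proves the lower bound in (\ref{split}).

Conversely, an optimal sequence for $(x,y)$ lies in $L_x\cup T\cup L_y$.
Delete its terms in $T$. This lowers the score by at most the sum in (\ref{split}) plus $O(g^2)$.
Now separate what remains into its $L_x$-part and its $L_y$-part.
A term $Z_i\in L_x$ acquires a new neighbor only if $Z_i^+=Z_j$ lies in $L_y$.
In that case $Z_i$ overlaps $Z_j$ but is disjoint from all $L_y$-terms before position $j$.
So the subsurface filled by the $L_y$-terms grows strictly at position $j$.
There are $O(g)$ such positions, and each accounts for at most $3g$ terms $Z_i$.
The terms in $L_y$ are treated symmetrically.
Thus $O(g^2)$ neighbors change, and (\ref{split}) follows.

Put $H(x,y)=S(x,y)-S(y,x)$.
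Since $K|T|=O(g^2)$, (\ref{split}) gives
\[
H(x,y)=(\alpha_x-\beta_x)-(\alpha_y-\beta_y)+\sum_{Z\in T}\omega_Z(x,y)+O(g^2).
\]
Hence $H(x,y)+H(y,z)+H(z,x)=O(g^2)$.
As $H$ is $\M_g$-invariant, $\Phi(f)=\lim H(x,f^nx)/n$ is a homogeneous quasimorphism of defect $O(g^2)$ which does not depend on $x$.

Finally, let $f$ be supported in a domain $W$ with $\xi(W)\leq\xi(Y)$.
Choose $x$ with $\partial W$ among its base curves, and let $Z\in\Y\setminus\{W\}$.
If $Z$ is nonannular, then either $\partial W$ cuts $Z$, or $Z$ is disjoint from $W$ and $f$ acts trivially on $\C(Z)$.
If $Z$ is an annulus, then so is $W$, and $Z$ is cut by a base curve or transversal of $x$ which $f$ fixes.
In all cases $d_Z(x,f^nx)\leq2\theta$.
So $W$ is the only domain that can be relevant for $(x,f^nx)$, which gives (a) and (b).
\end{proof}

\subsection{Overlapping pseudo-Anosov axes}\label{seccount}
We show that two pseudo-Anosov axes which run together for $Cg^3$ periods of each have the same endpoints.
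The reason is that powers of both classes shift one sequence of elements of $\pi_1Y$.
This sequence is a variant of Rauzy induction and of the unicorn paths of \cite{HPW}.

Let $u$ be pseudo-Anosov on $Y$, with dilatation $\lambda$.
Give $Y$ the flat structure of area $1$ in which $u$ stretches the horizontal direction.
The zeros and punctures are called \textit{cone points}. They have $O(g)$ prongs in total.
To \textit{flow} is to change the structure by ${\rm diag}(e^t,e^{-t})$.

Write $\wid$ and $\hgt$ for the horizontal and vertical variation of a path, and put $\slp=\hgt/\wid$.
A curve is represented by a geodesic made of saddle connections, which minimizes both variations.
Note that $\slp(ua)=\lambda^{-2}\slp(a)$.
Put
\[
\Theta_u=\lambda^{P},\qquad P=C_1g^3,
\]
where $C_1$ is a large absolute integer.
By (C2), we may assume that $\Theta_u$ exceeds any given absolute multiple of $g^2$.

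\begin{lemma}\label{thick}
\begin{description}
\item[{\rm (a)}] Every saddle connection satisfies $\wid\cdot\hgt\geq1/\Theta_u$.
\item[{\rm (b)}] A horizontal and a vertical segment meet if the product of their lengths is at least $\Theta_u$.
\item[{\rm (c)}] Some curve satisfies $\wid\cdot\hgt\leq\Theta_u$.
\end{description}
\end{lemma}
\begin{proof}
(a) Flow so that the saddle connection $\sigma$ has width and height $s$.
Apply (C2) to the surface punctured at all cone points.
For some $n=O(g^2)$, no essential curve of that surface misses both $\sigma$ and $u^n\sigma$.
So these two arcs cut $Y$ into discs, each containing at most one cone point.
Cone angles are at least $\pi$, so the area of each disc is at most the square of its perimeter.
Summing gives $1\leq(8\lambda^ns)^2$.

(b), (c) A power $U=u^j$ with $j=O(g)$ fixes a vertical prong.
Cutting along a suitable initial segment of this prong, and along the horizontal prongs until they reach it, gives a Markov partition for $U$ with $n=O(g)$ rectangles \cite[Expos\'es 9 and 10]{FLP}.
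The transition matrix is primitive, so its $n^2$-th power is positive by Wielandt's bound.
The heights form a Perron--Frobenius eigenvector, so their ratios are at most $\lambda^{jn^2}$.
Hence the largest width $w$ and the largest height $h$ satisfy $wh\leq\lambda^{jn^2}$.
Some essential curve runs at most twice over each side of the partition, which proves (c).

For (b), apply a power of $U$ so that the vertical segment has length between $2h$ and $2\lambda^jh$.
It then traverses a rectangle from bottom to top.
The horizontal segment has length at least $2\lambda^{jn^2}w$, so it traverses the $U^{n^2}$-image of a rectangle from left to right.
That image runs across every rectangle of the partition, so the segments meet.
\end{proof}

Let $X$ be the completed universal cover of the flat surface. It is a CAT(0) space.
The lifts of a curve $a$ are called $a$-\textit{lines}.
Two lines \textit{cross} if the corresponding hyperbolic geodesics do.
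Lines which cross meet in $X$, and lines which meet transversally at a regular point cross (see \cite[Section 2]{MT}).

Fix $\Theta\geq\Theta_u$, and write $A\approx B$ if $\Theta^{-O(1)}\leq A/B\leq\Theta^{O(1)}$.
By Lemma~\ref{thick}(a),
\begin{equation}\label{sep}
\wid\cdot\hgt\geq1/\Theta\quad\text{for every path in $X$ joining distinct cone points.}
\end{equation}
In particular, cone points remain at least $\Theta^{-1/2}$ apart under flowing.

\begin{lemma}\label{cross}
\begin{description}
\item[{\rm (a)}] Every saddle connection $\sigma$ of a curve $a$ has $\slp(\sigma)\approx\slp(a)$. If $a,b$ are adjacent in $\C(Y)$, then $\slp(a)\approx\slp(b)$.
\item[{\rm (b)}] There is an absolute $k_0$ with the following property. Suppose that $\slp(a)\geq\Theta^{k_0+1}\slp(b)$, and let $J$ be a segment of an $a$-line with $\hgt(J)^2\geq\Theta^{k_0}\slp(b)$. Then the number of $b$-lines crossing $J$ is $\approx\hgt(J)\wid(b)$, and so is the number crossing at regular interior points. In particular, $i(a,b)\approx\hgt(a)\wid(b)$.
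\end{description}
\end{lemma}
\begin{proof}
Call a straight segment \textit{shallow} if its slope is at most $\Theta^{-5}$, and \textit{steep} if its slope is at least $\Theta^5$.
We first show that a shallow and a steep segment of length $\Theta^2$ meet transversally in $Y$.

Take a part of the shallow segment of width $100\Theta$.
After a flow it has length $O(\Theta^{-3/2})$, so at most one cone point of $X$ is within a comparable distance of it.
Hence one of its two end pieces of width $4\Theta$ is the diagonal of a Euclidean rectangle without cone points.
Likewise the steep segment contains the diagonal of such a rectangle of height $4\Theta$.
By Lemma~\ref{thick}(b), we can choose the lifts so that the middle parts of long sides of the two rectangles meet.
The short sides have length less than $1$.
So the rectangles pass through each other, and their diagonals meet.

(a) If the slopes of two saddle connections have ratio at least $\Theta^{12}$, flow to make the slopes reciprocal.
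By (\ref{sep}) both then have length at least $\Theta^{5/2}$, so they meet transversally more than twice.
This is impossible within one curve or two adjacent curves.

(b) Flow so that $\slp(b)=\Theta^{-k_0/2}$.
For $k_0$ large, the saddle connections of $b$ are shallow, those of $a$ are steep, and all of them, as well as $J$, have length at least $\Theta^3$.
Cutting $J$ and $b$ into straight pieces of length about $\Theta^2$ gives the lower bound.

For the upper bound, cut them into pieces of length about $1/\Theta$.
Two lifts of a piece of $b$ which meet the same piece of $J$ differ by a deck transformation with displacement $O(1/\Theta)$ there.
Such a transformation is a rotation about the unique nearby puncture.
Only $O(1)$ of these rotations give a crossing, because a straight segment subtends an angle less than $\pi$, and a simple curve turns through at most one full cone angle at a puncture.

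For the last assertion, take $J$ to be one period of an $a$-line and note that $\hgt(a)^2\geq\slp(a)/\Theta$.
\end{proof}

\begin{lemma}\label{key}
There is an absolute constant $k$ with the following property.
Let $u,v$ be pseudo-Anosov on $Y$, with slope functions $\slp_u,\slp_v$.
Suppose that curves $a_1,\dots,a_5$ satisfy
\[
\slp_u(a_i)\geq\Theta_u^k\slp_u(a_{i+1}),\qquad\slp_v(a_i)\geq\Theta_v^k\slp_v(a_{i+1})\qquad(1\leq i\leq4).
\]
Then $u^m=v^n$ for some positive integers $m,n$.
\end{lemma}
\begin{proof}
Put $\Theta=\max\{\Theta_u,\Theta_v\}$. The implicit constants below are independent of $k$, which we take large.

\textit{Step 1: comparing the two flat structures.}
By Lemma~\ref{cross}(b), in either structure the slopes of $a_2,a_3,a_4$ are proportional, up to $\approx$, to the numbers $i(a_i,a_5)/i(a_1,a_i)$.
So their ratios in the two structures agree up to $\approx$.
Put $(a,c,b)=(a_2,a_3,a_4)$, and flow both structures so that $\slp(c)=1$.
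Then in both,
\[
\slp(a)\geq\Theta^{9k/10},\qquad\slp(b)\leq\Theta^{-9k/10},\qquad\wid(b)^2\approx\frac{i(a,b)\,i(c,b)}{i(a,c)},
\]
and there is a symmetric formula for $\hgt(a)$.
By Lemma~\ref{cross}(b), every curve intersects $a$ or $b$, so $a$ and $b$ fill $Y$.

Consider the arrangement of $a$-lines and $b$-lines in the hyperbolic plane.
In either flat structure, its vertices determine points of $X$, in weakly the same order along each line.
Put
\[
\epsilon=\Theta^{-k/3},\qquad R=\Theta^{k/10},\qquad\eta=1/(10\Theta R),
\]
so that $\epsilon$ is much smaller than $\eta$.
Lemma~\ref{cross}(b) applies to segments of $a$-lines of length at least $\epsilon$, and symmetrically to $b$-lines.
It has two consequences.
\begin{description}
\item[{\rm (i)}] Every edge of the arrangement has length less than $\epsilon$ in both structures.
\item[{\rm (ii)}] An edge path along a line which has length at most $\Theta^t$ in one structure, where $t\geq0$, has length at most $\Theta^{t+O(1)}$ in the other.
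\end{description}

\textit{Step 2: a sequence defined by $a$ and $b$ alone.}
If $Y$ is closed, choose a face of $a\cup b$ with at least six sides. Otherwise choose a face containing a puncture.
By Euler's formula the face has $O(g)$ sides.
Choose a lift of it, with stabilizer $\Pi\subset\pi_1Y$. This group is trivial or maximal peripheral.
Let four consecutive sides of the lift lie on the lines $B',A,B,A'$, where $A,A'$ are $a$-lines.
The lines $A'$ and $B'$ do not cross, since otherwise the lifted face would be a quadrilateral.

Let $z$ be the vertex $A\cap B$, and choose rays $A^+\subset A$ and $B^+\subset B$ starting at $z$.
Put
\[
\mathcal P=\{\gamma\in\pi_1Y\setminus\Pi : \gamma A^+\text{ and }B^+\text{ share a vertex}\}.
\]
The two \textit{coordinates} of $\gamma$ are the numbers of edges from $\gamma z$ and from $z$ to that vertex.
The flat lengths of these two edge paths are the \textit{lengths} of $\gamma$.
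Call $\gamma$ a \textit{record} if no other element of $\mathcal P$ has both coordinates at most those of $\gamma$.
We order the records by increasing second coordinate, or equivalently by decreasing first coordinate.

\textit{Step 3: the records are periodic in a long range.}
Work in the structure of $u$.
Some cone point $p$ lies within $10\epsilon$ of $z$.
Otherwise, by (i), the nearly vertical line $A'$ and the nearly horizontal line $B'$ would cross in a Euclidean disc about $z$.
A generator of $\Pi$ moves $z$, and hence $p$, by $O(g\epsilon)$, so it fixes $p$.
Thus $\Pi$ is the stabilizer of $p$.

By (\ref{sep}), no other cone point is within $\eta$ of the initial segment of length $3R$ of any prong at $p$.
Over length $3R$, the ray $B^+$ has vertical variation at most $\epsilon$.
So it stays within $O(\epsilon)$ of a horizontal prong $\ell_B$ at $p$.
Likewise $A^+$ follows a vertical prong $\ell_A$ at $p$.
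Put
\[
\mathcal P_u=\{\gamma\in\pi_1Y\setminus\Pi : \gamma\ell_A\text{ meets }\ell_B\}.
\]
For $\gamma\in\mathcal P_u$, let its lengths $r,s$ be the distances from $\gamma p$ and from $p$ to the meeting point.
Use them to define the records of $\mathcal P_u$.

Consider elements of $\mathcal P_u$ with $r,s\leq3R$.
By (\ref{sep}) they have $r,s\geq\eta$.
Two distinct ones $\gamma,\gamma'$ have $\gamma p\neq\gamma'p$, because in a CAT(0) space two rays from one point cannot both meet $\ell_B$ orthogonally.
Applying (\ref{sep}) to the path from $\gamma p$ to $\gamma'p$ through $\ell_B$ gives $|s-s'|\geq\eta$.
Symmetrically, $|r-r'|\geq\eta$.

Each of these intersections therefore persists when the prongs are replaced by the rays, and their order along both is unchanged.
Conversely, suppose that $\gamma\in\mathcal P$ has lengths at most $2R$.
Since $\gamma p\neq p$, its vertex is at distance at least $\eta/2$ from all cone points, so the prongs meet nearby.
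Thus an element of $\mathcal P$ or $\mathcal P_u$ with lengths at most $2R$ belongs to the other set too, with the same lengths up to $O(\epsilon)$.
Being a record depends only on elements with smaller coordinates.
It follows that the two sets have the same records in the range of lengths at most $R$, and that these form a consecutive block in both sequences.

A power $U=u^j$ with $j=O(g)$ has a lift to $X$ fixing $p$ and its prongs.
The induced automorphism $U_*$ of $\pi_1Y$ permutes $\mathcal P_u$ and replaces $(r,s)$ by $(\lambda^{-j}r,\lambda^js)$.
So it shifts the records of $\mathcal P_u$ by a fixed number of places.
Hence $U_*$ shifts the records of $\mathcal P$ by a fixed number of places as long as the lengths stay below $R$.
The same argument gives a power $V$ of $v$ and an automorphism $V_*$ with this property in the other structure.

\textit{Step 4: the two shifts commute.}
By Lemma~\ref{thick}(b), $\mathcal P_u$ has a record $\gamma_0$ with lengths at most $\Theta$.
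For $0\leq i\leq Cg$, the record $\gamma_i=U_*^i\gamma_0$ has lengths at most $\Theta^2$.
Applying $U_*^{\pm1}$ or $V_*^{\pm1}$, or changing the structure by (ii), increases a bound on the lengths by a factor $\Theta^{O(1)}$.
For $k$ large, all four steps of the commutator $\kappa=[U_*,V_*]$ therefore keep $\gamma_i$ in the range where they act as shifts.
So $\kappa$ fixes every $\gamma_i$.

The group $\langle\gamma_0,\gamma_1\rangle$ contains a nontrivial nonperipheral element $\gamma$.
Otherwise it would lie in a peripheral cyclic group preserved by $U_*$, forcing $\gamma_1=\gamma_0$.
The subsurfaces filled by $\gamma,U\gamma,\dots,U^i\gamma$ increase strictly until they equal $Y$, since $U$ is pseudo-Anosov.
This takes $O(g)$ steps.
Hence $[U,V]$ fixes each member of a filling collection of closed curves, and so has finite order.

Realize $[U,V]$ as a hyperbolic isometry.
Then $\kappa$ is induced by an isometry of the hyperbolic plane which commutes with two hyperbolic elements with different axes.
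So $\kappa$ is trivial, and $U$ and $V$ commute.
Thus $u^m=v^n$ with $m>0$ and $n\neq0$.
If $n<0$, then $\slp_v$ is a constant multiple of $1/\slp_u$, contrary to the hypothesis.
\end{proof}

It remains to build the gauge. We use the counting functions of Fujiwara \cite{Fuj} and Bestvina--Fujiwara \cite{BF}.

\begin{proof}[Proof of Proposition~\ref{count}]
We first locate slopes along the axis of any pseudo-Anosov element $v$, of dilatation $\lambda_v$.
By (C1), its fixed points at infinity are joined by a $(1,O(1))$-quasigeodesic $L_v$, and $v^nL_v(t)$ is within $O(1)$ of $L_v(t+n|v|)$ for all $n$ and $t$.
Take a curve $\alpha$ as in Lemma~\ref{thick}(c), and flow so that $\slp_v(\alpha)=1$.
Parametrize $L_v$ so that $L_v(0)$ is closest to $\alpha$.

By (C2) there is $n=O(g^2)$ such that, whenever $i\leq t/|v|\leq i+1$, the point $L_v(t)$ is within $O(1)$ of a geodesic from $v^{i-n}\alpha$ to $v^{i+n}\alpha$.
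By (C3) it is then within $O(1)$ of a curve $v^i\beta$, where $\beta$ has width and height at most $\Theta_v^{O(1)}$.
Lemmas~\ref{thick}(a) and \ref{cross}(a) now give
\begin{equation}\label{time}
\slp_v(a)=\lambda_v^{-2t/|v|}\,\Theta_v^{O(1)}\qquad\text{if }d(a,L_v(t))=O(1).
\end{equation}

Let $o=L_u(0)$, so that $n|u|\leq d(o,u^no)\leq n|u|+W-1$ for all $n\geq0$, where $W$ is an absolute integer.
Let $N$ be a large absolute multiple of $P$, and let $\sigma$ be a geodesic from $o$ to $u^{4N}o$.
By (C2) we can make its length exceed any absolute constant, in particular $2W$.
For an edge path $\pi$, let $|\pi|_\sigma$ be the largest number of nonoverlapping oriented $G_Y$-translates of $\sigma$ in $\pi$.
Put
\[
\delta(a,b)=\min_\pi\,\bigl(|\pi|-W|\pi|_\sigma\bigr),
\]
where $\pi$ ranges over the paths from $a$ to $b$.

Then $d/2\leq\delta\leq d$, and $\delta$ satisfies the triangle inequality.
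Replacing subpaths by geodesics shows that minimizing paths are $(2,4W)$-quasigeodesics.
If $m$ lies on a minimizing path from $a$ to $b$, then $\delta(a,m)+\delta(m,b)\leq\delta(a,b)+W$.
All minimizing paths between the vertices of a triangle pass within $O(1)$ of its center.
Hence
\[
\omega(a,b)=\bigl(\delta(b,a)-\delta(a,b)\bigr)/C
\]
is a gauge for a suitable absolute $C$.

Let $v\in G_Y$ be pseudo-Anosov with $|v|\leq|u|$, and put $o'=L_v(0)$.
Suppose that a minimizing path from $o'$ to $v^no'$, with $n>0$, contains a translate $\psi\sigma$.
The five curves $a_i=\psi u^{(i-1)N}o$ then lie within $O(1)$ of points of $L_v$ which occur in increasing order at spacing $N|u|\geq N|v|$.
By (\ref{time}) and the choice of $N$, they satisfy the hypothesis of Lemma~\ref{key} for $v$.
They satisfy it for $\psi u\psi^{-1}$ as well.
So a positive power of $v$ is conjugate in $G_Y$ to a positive power of $u$.
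If there is no such conjugacy, we conclude that
\[
\delta(o',v^no')=d(o',v^no')\qquad\text{for all }n>0.
\]

Applying this to $v$ and $v^{-1}$ gives the vanishing statement.
Since $u$ is chiral, it also applies to $u^{-1}$, whose axis we take to be $L_u$ reversed.
So $\delta(u^{4Nn}o,o)\geq4Nn|u|$.
On the other hand, concatenating $n$ translates of $\sigma$ gives $\delta(o,u^{4Nn}o)\leq4Nn|u|-n$.
Therefore $\bar\omega(u)\geq1/(4NC)$.
Since $N=O(g^3)$, the proposition is proved.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bav} C. Bavard, Longueur stable des commutateurs, Enseign. Math. 37 (1991).
\bibitem{Beh} J. Behrstock, Asymptotic geometry of the mapping class group and Teichm\"uller space, Geom. Topol. 10 (2006).
\bibitem{BBF} M. Bestvina, K. Bromberg and K. Fujiwara, Stable commutator length on mapping class groups, Ann. Inst. Fourier 66 (2016).
\bibitem{BBFS} M. Bestvina, K. Bromberg, K. Fujiwara and A. Sisto, Acylindrical actions on projection complexes, Enseign. Math. 65 (2019).
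\bibitem{BF} M. Bestvina and K. Fujiwara, Bounded cohomology of subgroups of mapping class groups, Geom. Topol. 6 (2002).
\bibitem{BFL} B. Br\"uck, F. Fournier-Facio and C. L\"oh, Median quasimorphisms on CAT(0) cube complexes and their cup products, Geom. Dedicata 218 (2024).
\bibitem{Cal} D. Calegari, scl, MSJ Memoirs 20, 2009.
\bibitem{CF} D. Calegari and K. Fujiwara, Stable commutator length in word-hyperbolic groups, Groups Geom. Dyn. 4 (2010).
\bibitem{CMS} D. Calegari, N. Monden and M. Sato, On stable commutator length in hyperelliptic mapping class groups, Pacific J. Math. 272 (2014).
\bibitem{EK} H. Endo and D. Kotschick, Bounded cohomology and non-uniform perfection of mapping class groups, Invent. Math. 144 (2001).
\bibitem{FM} B. Farb and D. Margalit, A primer on mapping class groups, Princeton Univ. Press, 2012.
\bibitem{FLP} A. Fathi, F. Laudenbach and V. Po\'enaru, Travaux de Thurston sur les surfaces, Ast\'erisque 66--67 (1979).
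\bibitem{Fuj} K. Fujiwara, The second bounded cohomology of a group acting on a Gromov-hyperbolic space, Proc. London Math. Soc. 76 (1998).
\bibitem{GT} V. Gadre and C.-Y. Tsai, Minimal pseudo-Anosov translation lengths on the complex of curves, Geom. Topol. 15 (2011).
\bibitem{HPW} S. Hensel, P. Przytycki and R. Webb, 1-slim triangles and uniform hyperbolicity for arc graphs and curve graphs, J. Eur. Math. Soc. 17 (2015).
\bibitem{Kor} M. Korkmaz, Stable commutator length of a Dehn twist, Michigan Math. J. 52 (2004).
\bibitem{Kot} D. Kotschick, Stable length in stable groups, Adv. Stud. Pure Math. 52 (2008).
\bibitem{LN} G. Levitt and J.-L. Nicolas, On the maximum order of torsion elements in ${\rm GL}(n,\mathbb{Z})$ and ${\rm Aut}(F_n)$, J. Algebra 208 (1998).
\bibitem{Man} J. Mangahas, Uniform uniform exponential growth of subgroups of the mapping class group, Geom. Funct. Anal. 19 (2010).
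\bibitem{MM} H. Masur and Y. Minsky, Geometry of the complex of curves II: hierarchical structure, Geom. Funct. Anal. 10 (2000).
\bibitem{MT} Y. Minsky and S. Taylor, Fibered faces, veering triangulations, and the arc complex, Geom. Funct. Anal. 27 (2017).
\bibitem{Mon} N. Monden, On upper bounds on stable commutator lengths in mapping class groups, Topology Appl. 159 (2012).
\bibitem{Pen} R. Penner, Bounds on least dilatations, Proc. Amer. Math. Soc. 113 (1991).
\bibitem{PS} P. Przytycki and A. Sisto, A note on acylindrical hyperbolicity of mapping class groups, Adv. Stud. Pure Math. 73 (2017).
\bibitem{Vok} K. Vokes, Uniform quasiconvexity of the disc graphs in the curve graphs, in: Beyond hyperbolicity, London Math. Soc. Lecture Note Ser. 454, 2019.
\bibitem{Webb} R. Webb, Combinatorics of tight geodesics and stable lengths, Trans. Amer. Math. Soc. 367 (2015).
\end{thebibliography}
\end{document}
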